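\documentclass[a4paper,11pt]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Catperf}{\mathrm{Cat}_\infty^{\mathrm{perf}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\BGL}{\mathrm{BGL}}
\newcommand{\lto}{\longrightarrow}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Eq}{Eq}
\DeclareMathOperator{\fib}{fib}
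\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator*{\colim}{colim}

\renewcommand{\theenumi}{\roman{enumi}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{A fibre square for chromatically localized algebraic \textit{K}-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the purity theorem, the $T(n)$-local $K$-theory of a ring spectrum $A$ sees only the chromatic heights $n-1$ and $n$ of $A$. We determine the contribution of height $n$: at every prime and for every $n\geq 1$, the fibre of $K(A)\to K(L_{T(n-1)}A)$ is $T(n)$-locally equivalent to $\Sigma\THH(A)_{h\T}$. We also prove purity with Morava $K$-theories in place of telescopes, which answers a question of Land--Mathew--Meier--Tamme. As applications, we describe the $T(n)$-local $K$-theory of the $T(n-1)$-local sphere in terms of $\CP^\infty$ for all $n\geq 2$, and we show that $L_{K(n)}K(K(n))$ is non-zero for all $n\geq 1$.
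\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Algebraic $K$-theory mixes chromatic heights: the height $n$ part of $K(A)$ is not a function of the height $n$ part of the ring spectrum $A$. The mixing is, however, limited to adjacent heights. This is the purity theorem of Land--Mathew--Meier--Tamme and Clausen--Mathew--Naumann--Noel, which extends a height one result of Bhatt--Clausen--Mathew \cite{BCM}. Fix a prime $p$, let $T(n)$ be a telescope of height $n$, and put $T(0)=\bbS[\frac1p]$.

\begin{thm}[{\cite[Purity Theorem]{LMMT}, \cite{CMNN}}]\label{purity}
Let $n\geq 1$. Every $T(n-1)\oplus T(n)$-equivalence of ring spectra $A\to A'$ induces a $T(n)$-equivalence $K(A)\to K(A')$.
\end{thm}

The theorem has since been carried over to dualizable categories by Ben-Moshe \cite{BenMoshe} and Jin \cite{Jin}. Neither of the two heights can be omitted from it \cite[Remark~3.11]{LMMT}, but it does not say what either of them contributes.

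In low heights, more is known. Goodwillie \cite{Goodwillie} identified the rational relative $K$-theory of a nilpotent extension with shifted cyclic homology, and the Beilinson fibre square of Antieau--Mathew--Morrow--Nikolaus \cite{AMMN} is a rationalized $p$-adic version of his theorem. At height one, for $p$ odd and $A$ connective, Devalapurkar--Raksit \cite[Theorem~0.4.2]{DR} proved that the fibre of $K(A)\to K(\pi_0(A)[\frac1p])$ is $K(1)$-locally $\Sigma\THH(A)_{h\T}$, where $\T$ is the circle group. Their proof rests on a computation of $\THH(\Z)$ in terms of the image of $J$. This suggests the following problem.
\begin{quote}
At arbitrary height $n$, what exactly does $L_{T(n)}K(A)$ lose when $A$ is replaced by its localization at the single height $n-1$?
\end{quote}
Our main result solves it for all heights, all primes, and all ring spectra.

\begin{introthm}\label{thmA}
Let $n\geq 1$. For every ring spectrum $A$ there is a natural pullback square
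\[
\begin{tikzcd}
L_{T(n)}K(A) \ar[r]\ar[d,"\tr"'] & L_{T(n)}K(L_{T(n-1)}A) \ar[d]\\
(L_{T(n)}\THH(A))^{h\T} \ar[r,"\can"] & L_{T(n)}\big((L_{T(n)}\THH(A))^{t\T}\big).
\end{tikzcd}
\]
In particular, there is a natural fibre sequence
\[
L_{T(n)}\big(\Sigma\THH(A)_{h\T}\big)\lto L_{T(n)}K(A)\lto L_{T(n)}K(L_{T(n-1)}A).
\]
\end{introthm}

The first term of this sequence depends only on $L_{T(n)}A$ and the last only on $L_{T(n-1)}A$. Theorem~\ref{thmA} therefore contains Theorem~\ref{purity}. It does not give a new proof of that theorem, which is one of our inputs. Theorem~\ref{thm:categories} is a version for stable $\infty$-categories.

Since the telescope conjecture fails at heights at least $2$ \cite{BHLS}, Theorem~\ref{purity} does not formally imply its analogue for Morava $K$-theories. Whether this analogue holds is asked in \cite[Question~3.10]{LMMT}. We answer the question by proving purity with coefficients in any $\E_\infty$-ring.

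\begin{introthm}\label{thmB}
Let $n\geq 2$.
\begin{enumerate}
\item Let $E$ be an $\E_\infty$-ring. Every $E\otimes(T(n-1)\oplus T(n))$-equivalence of ring spectra induces an $E\otimes T(n)$-equivalence on $K$-theory.
\item For every ring spectrum $A$, the map $K(A)\to K(L_{K(n-1)\oplus K(n)}A)$ is a $K(n)$-equivalence, and there is a natural fibre sequence
\[
L_{K(n)}\big(\Sigma\THH(A)_{h\T}\big)\lto L_{K(n)}K(A)\lto L_{K(n)}K(L_{K(n-1)}A).
\]
\end{enumerate}
\end{introthm}

This is best possible: $K(n-1)\oplus K(n)$ represents the smallest Bousfield class whose equivalences are inverted by $L_{K(n)}K$, see Corollary~\ref{cor:optimal}.

The proof of Theorem~\ref{thmA} starts from the method of \cite{AMMN} and \cite{DR}. One takes a connective $\E_\infty$-ring $R$ with its trivial cyclotomic structure and compares it with $B=\tau_{\geq0}(R^{tC_p})$. In those papers $R$ has height $0$ or $1$, and $B$ is identified with $\THH(\F_p)$ or $\THH(\Z)^\wedge_p$. We take $R=\tau_{\geq 0}L_{T(n)}\bbS$, and the new point is that no identification of $B$ is needed. It suffices that $B$ is $T(n)$-acyclic, which follows from Kuhn's Tate vanishing theorem. We then apply purity to $Z\otimes B$, where $Z$ is the centre of a finitely presented approximation to a $T(n-1)$-acyclic ring, and transport the resulting vanishing along the trace. The idea of applying the equivariant trace to such a Tate construction is due to Yuan \cite{Yuan}, who used it to prove non-vanishing. The proof of Theorem~\ref{thmB} follows the plus construction argument of \cite[Proposition~3.1]{LMMT}. The additional ingredient is an acyclicity statement for infinite loop spaces, which we derive from an analysis of spectra of units going back to Ando--Hopkins--Rezk \cite[\S4]{AHR}.

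\subsection*{Local spheres}

Theorem~\ref{thmA} can also be read as a formula for its right-hand term. For the sphere spectrum this formula can be made explicit. The $p$-th power map of $\CP^\infty=B\T$ has fibre $BC_p$, so Tate vanishing provides it with a transfer. This is an endomorphism $\theta$ of $L_{T(n)}\Sigma^\infty_+\CP^\infty$, whose definition we recall in Section~\ref{sec:spheres}.

\begin{introthm}\label{thmC}
For $n\geq 2$ there is a fibre sequence
\[
L_{T(n)}(\bbS\oplus\Sigma^{-1}\bbS)\lto L_{T(n)}K(L_{T(n-1)}\bbS)\lto \Sigma\cofib(\id-\theta).
\]
After $K(n)$-localization, its middle term becomes $L_{K(n)}K(L_{K(n-1)}\bbS)$.
\end{introthm}

For the $K(1)$-local sphere, Levy \cite{Levy} has given an integral description of a different kind, in terms of the $K$-theory of discrete rings and topological cyclic homology. The height one counterpart of Theorem~\ref{thmC} is the analysis of $\TC(\Z)$ in \cite[\S2]{DR}.

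\subsection*{Further applications}

When height $n-1$ is absent, Theorem~\ref{thmA} computes all of $T(n)$-local $K$-theory.

\begin{introcor}\label{corD}
Let $n\geq 1$.
\begin{enumerate}
\item If $A$ is a $T(n-1)$-acyclic ring spectrum, then $L_{T(n)}K(A)\simeq L_{T(n)}(\Sigma\THH(A)_{h\T})$.
\item The $T(n)$-local $K$-theory of the $\infty$-category of finite $p$-local spectra of type at least $n$ is $L_{T(n)}\Sigma\Sigma^\infty_+\CP^\infty$.
\item The spectra $K(K(n))$ and $K(k(n))$ are not $K(n)$-acyclic, and hence not $T(n)$-acyclic.
\end{enumerate}
\end{introcor}

Part (iii) answers a question of Land. It is recorded by Angelini-Knoll--Bay{\i}nd{\i}r \cite[Remark~9.3]{AKB}, who treat the case $n=1$ using \cite{DR}.

\bigskip

\noindent\textsc{Conventions.}
The prime $p$ is fixed and arbitrary. Ring spectra are $\E_1$-algebras in spectra, and $K$ denotes non-connective $K$-theory. A spectrum $X$ is $M$-acyclic if $M\otimes X=0$, and a map is an $M$-equivalence if its fibre is $M$-acyclic. A space is $M$-acyclic if its reduced $M$-homology vanishes. From now on we fix $n\geq 1$ and abbreviate $L=L_{T(n)}$. In expressions such as $L\Sigma X_{h\T}$, the localization is applied last.

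\section{Preliminaries}

\subsection{Chromatic localizations}

As in \cite{LMMT}, we write $L_i^{p,f}$ for localization at $T(0)\oplus\dots\oplus T(i)$. For $i\geq 0$, let $\Sp^\omega_{>i}$ be the $\infty$-category of finite $p$-local spectra of type greater than $i$. We use the following known results.

\begin{lemma}\label{lem:chromatic}
Let $j\geq 1$.
\begin{enumerate}
\item Bounded above spectra are $T(j)$-acyclic, and a spectrum $X$ is $T(j)$-acyclic if and only if $X/p$ is. The telescope $T(j)$ may be chosen to be a ring spectrum. A ring spectrum is $T(j)$-acyclic if and only if it is $K(j)$-acyclic.
\item The localization $L_i^{p,f}$ is smashing, and its kernel is generated by $\Sp^\omega_{>i}$. In particular, $L_i^{p,f}$-local spectra are $T(j)$-acyclic for $j>i$. Moreover, $L_j^{p,f}X$ is the pullback of
\[
L_{j-1}^{p,f}X\lto L_{j-1}^{p,f}L_{T(j)}X\longleftarrow L_{T(j)}X.
\]
\item \emph{(Bousfield, Kuhn)} The functor $L_{T(j)}$ factors through the functor $\Omega^\infty$ to pointed spaces. Consequently, $L_{T(j)}X$ is a natural retract of $L_{T(j)}\Sigma^\infty\Omega^\infty X$.
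\item \emph{(Bousfield)} There is an integer $m\geq 2$, depending on $n$, such that $\Sigma^\infty\Omega^\infty X$ is $L_n^{p,f}$-acyclic for every $m$-connective $L_n^{p,f}$-acyclic spectrum $X$.
\item \emph{(Kuhn)} If $X$ is a $T(j)$-local spectrum with $C_p$-action, then $X^{tC_p}$ is $T(j)$-acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii) see \cite[Lemmas~2.2, 2.3, 2.6, 2.7]{LMMT} and their proofs. For (iii) see \cite[Theorem~1.1]{KuhnGuide} and the proof of \cite[Proposition~2.9]{LMMT}. Part (iv) is contained in \cite[Proposition~2.11]{LMMT}, which rests on \cite{Bousfield}. Part (v) is \cite[Theorem~1.5]{KuhnTate}.
\end{proof}

We will use without comment that, by (i), connective covers and $p$-adic equivalences are $T(n)$-equivalences. We also recall that Morava $E$-theory $E_j$ is an $\E_\infty$-ring with the Bousfield class of $K(0)\oplus\dots\oplus K(j)$, and that the associated localization $L_j$ is smashing \cite{Ravenel}.

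\subsection{Acyclic infinite loop spaces}

The next proposition refines Lemma~\ref{lem:chromatic}(iv). It is not needed for Theorem~\ref{thmA}. The boundedness of the spectrum $d$ in its proof is a form of \cite[Theorem~4.11]{AHR}.

\begin{prop}\label{prop:loops}
Let $m$ be as in Lemma~\ref{lem:chromatic}(iv), and let $E$ be an $L_n^{p,f}$-local $\E_\infty$-ring. If $F$ is an $m$-connective $E$-acyclic spectrum with $F[\frac1p]=0$, then the space $\Omega^\infty F$ is $E$-acyclic.
\end{prop}

\begin{proof}
We show that $E\otimes\Sigma^\infty_+\Omega^\infty F$ is an initial $\E_\infty$-$E$-algebra. Let $Q$ be any $\E_\infty$-$E$-algebra and put $g=\tau_{\geq1}\mathrm{gl}_1(Q)$. The space of $\E_\infty$-$E$-algebra maps $E\otimes\Sigma^\infty_+\Omega^\infty F\to Q$ is $\Map(F,\mathrm{gl}_1(Q))\simeq\Map(F,g)$. Let $d$ be the fibre of $g\to L_n^{p,f}g$. It suffices to see that $\Map(F,d)$ and $\Map(F,L_n^{p,f}g)$ are contractible. For both we use the equivalence of pointed spaces $\Omega^\infty g\simeq\Omega^\infty\tau_{\geq1}Q$ given by subtracting the unit.

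Put $W=\Omega^\infty\tau_{\geq m}d$. The spectrum $d$ is $L_n^{p,f}$-acyclic, hence so is $\tau_{\geq m}d$, and by Lemma~\ref{lem:chromatic}(iv) so is $\Sigma^\infty W$. Since $Q$ is $L_n^{p,f}$-local and $W$ is connected, the spaces
\[
\Map_*(W,\Omega^\infty g)\simeq\Map(\Sigma^\infty W,Q)
\qquad\text{and}\qquad
\Map_*(W,\Omega^\infty L_n^{p,f}g)
\]
are contractible. Therefore $\Map_*(W,\Omega^\infty d)$ is contractible. In particular, the canonical map $W\to\Omega^\infty d$ is null, so $\pi_k d=0$ for $k\geq m$. As $F$ is $m$-connective, $\Map(F,d)$ is contractible.

Next we show that $\map(F,L_j^{p,f}g)=0$ for $0\leq j\leq n$. For $j=0$ this holds because $F[\frac1p]=0$. For $j\geq1$, Lemma~\ref{lem:chromatic}(iii) gives $L_{T(j)}g\simeq L_{T(j)}Q$. So $L_{T(j)}g$ and $L_{j-1}^{p,f}L_{T(j)}g$ admit $E$-module structures, and $\map(F,-)$ vanishes on them. The claim follows by induction from the pullback in Lemma~\ref{lem:chromatic}(ii).
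\end{proof}

\subsection{Cyclotomic spectra}\label{sec:cyclotomic}

We follow Nikolaus--Scholze \cite{NS}. For a spectrum $X$ with $\T$-action, we regard $X_{hC_p}$, $X^{hC_p}$ and $X^{tC_p}$ as spectra with $\T$-action through $\T/C_p\cong\T$. The $C_p$-norm gives a fibre sequence
\[
(X_{hC_p})^{h\T}\xrightarrow{\ \iota_X\ }X^{h\T}\xrightarrow{\ \can\ }(X^{tC_p})^{h\T}.
\]
By transitivity of norms, the $\T$-norm $\Nm_X\colon\Sigma X_{h\T}\to X^{h\T}$ is the composite $\iota_X\mu_X$, where
\[
\mu_X\colon\Sigma X_{h\T}\simeq\Sigma(X_{hC_p})_{h\T}\lto (X_{hC_p})^{h\T}
\]
is the $\T$-norm of $X_{hC_p}$. If $X$ is bounded below, then $X^{t\T}\to(X^{tC_p})^{h\T}$ is a $p$-completion \cite[Lemma~II.4.2]{NS}, and so $\mu_X$ is a $p$-adic equivalence.

Localizing the norm sequence of $LX$ gives a natural fibre sequence
\begin{equation}\label{eq:norm}
L\Sigma X_{h\T}\xrightarrow{\ \nu_X\ }(LX)^{h\T}\lto L\big((LX)^{t\T}\big).
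\end{equation}
Its three terms invert equivariant maps that are $T(n)$-equivalences of underlying spectra.

For a cyclotomic spectrum $X$ with Frobenius $\varphi\colon X\to X^{tC_p}$, we put
\begin{equation}\label{eq:TC}
\TC(X)=\fib\big(\can-\varphi^{h\T}\colon X^{h\T}\to(X^{tC_p})^{h\T}\big).
\end{equation}
For bounded below $X$ this agrees $p$-adically with the usual topological cyclic homology \cite[Corollary~1.5]{NS}. We write $\pi_X\colon L\TC(X)\to(LX)^{h\T}$ for the map induced by the projection to $X^{h\T}$.

A spectrum $M$ determines a cyclotomic spectrum $M^\triv$ with trivial action. Its Frobenius is the composite of the canonical maps $\psi\colon M\to M^{hC_p}$ and $M^{hC_p}\to M^{tC_p}$. The functor $\THH$ from ring spectra to cyclotomic spectra is symmetric monoidal \cite[\S IV.2]{NS}.

\begin{lemma}\label{lem:CMM}
The functor $L\TC$, from connective cyclotomic spectra to $T(n)$-local spectra, preserves colimits. If $X$ is a connective cyclotomic spectrum, then $M\mapsto L\TC(X\otimes M^\triv)$ inverts $T(n)$-equivalences of connective spectra.
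\end{lemma}

\begin{proof}
By \cite[Theorem~2.7]{CMM}, the functor $\TC/p$ preserves all colimits of connective cyclotomic spectra. This gives the first claim. It also shows that $\TC(X\otimes M^\triv)/p\simeq M\otimes\TC(X)/p$ naturally in connective $M$, which gives the second.
\end{proof}

\subsection{Stable \texorpdfstring{$\infty$}{infinity}-categories and the trace}

Let $\Catperf$ be the $\infty$-category of small idempotent complete stable $\infty$-categories. The functors $K$ and $\THH$ on $\Catperf$ send exact sequences to fibre sequences and preserve filtered colimits, and there is a natural cyclotomic trace $K\to\TC$ \cite{BGT}. We denote the resulting map $LK(\cC)\to(L\THH(\cC))^{h\T}$ by $\tr$. The cyclic bar construction shows that $\THH$ preserves $M$-equivalences of ring spectra, for every spectrum $M$. We call $\cC\in\Catperf$ \emph{$M$-acyclic} if all its mapping spectra are $M$-acyclic.

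For $i\geq0$ put $L_i^{p,f}\cC=\Perf(L_i^{p,f}\bbS)\otimes\cC$. Tensoring the exact sequence of \cite[Lemma~3.7]{LMMT} for the sphere with $\cC$ gives a natural exact sequence
\begin{equation}\label{eq:loc}
\Sp^\omega_{>i}\otimes\,\cC\lto\cC\lto L_i^{p,f}\cC.
\end{equation}
Its first term is $T(0)\oplus\dots\oplus T(i)$-acyclic, because it is generated by objects $V\otimes x$ with $V\in\Sp^\omega_{>i}$. The spectrum $\THH(L_i^{p,f}\cC)$ is an $L_i^{p,f}\bbS$-module, so it is $T(n)$-acyclic if $i<n$.

\begin{lemma}\label{lem:End}
Let $V$ be a finite $p$-local spectrum of type $j\geq1$. There is a functor $\Perf(\End(V)\otimes A)\to\Perf(A)$, natural in the ring spectrum $A$, which induces a $T(n)$-equivalence on $\THH$ if $j\leq n$ and on $K$-theory if $j\leq n-1$.
\end{lemma}

\begin{proof}
The thick subcategory theorem gives $\Sp^\omega_{>j-1}\simeq\Perf(\End(V))$, and we take the first functor of \eqref{eq:loc}. We have just seen the claim about $\THH$. If $j\leq n-1$, then $L_{j-1}^{p,f}A$ is $T(n-1)\oplus T(n)$-acyclic, so its $K$-theory is $T(n)$-acyclic by Theorem~\ref{purity}.
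\end{proof}

To pass to connective covers in a Morita invariant way, we use the stable envelope, as in \cite[\S3.3]{LMMT}. Let $\Stab$ be the left adjoint of the forgetful functor from $\Catperf$ to additive $\infty$-categories, and let $\epsilon\colon\Stab(\cC)\to\cC$ be the counit. The objects of $\cC$ generate $\Stab(\cC)$ as a thick subcategory, and their mapping spectra there are the connective covers of those in $\cC$. For a finite set $S$ of objects of $\cC$, let $A_S$ be the endomorphism ring spectrum of their sum. Passing to the thick subcategories generated by $S$ exhibits $\epsilon$ as the filtered colimit of the functors
\begin{equation}\label{eq:filtered}
\Perf(\tau_{\geq0}A_S)\lto\Perf(A_S).
\end{equation}

\begin{lemma}\label{lem:Stab}
Let $\cC\in\Catperf$. If $n=1$, assume that $\cC$ is $T(0)$-acyclic. Then $\THH(\Stab(\cC))$ is connective, and the maps
\[
\THH(\Stab(\cC))\to\THH(\cC)\qquad\text{and}\qquad K(\cC)\leftarrow K(\Stab(\cC))\to\TC(\Stab(\cC))
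\]
are $T(n)$-equivalences.
\end{lemma}

\begin{proof}
By \eqref{eq:filtered} and Lemma~\ref{lem:CMM}, it suffices to prove the corresponding claims for the map $\tau_{\geq0}A\to A$, where $A=A_S$. This map is a $T(n-1)\oplus T(n)$-equivalence; for $n=1$, note that $p$ is nilpotent in $\pi_0A$. So it induces $T(n)$-equivalences on $\THH$ and, by Theorem~\ref{purity}, on $K$-theory.

For $n\geq2$, the trace $K(\tau_{\geq0}A)\to\TC(\tau_{\geq0}A)$ is a $T(n)$-equivalence by \cite[Corollary~4.30]{LMMT}. For $n=1$, the Dundas--Goodwillie--McCarthy theorem \cite{DGM} identifies its fibre $p$-adically with that of $K(\pi_0A)\to\TC(\pi_0A)$. These two spectra are modules over $K(\Z/p^k)$ for some $k$, which is $T(1)$-acyclic by Theorem~\ref{purity}.
\end{proof}

\section{Proofs of Theorems~\ref{thmA} and~\ref{thmB}}

We first construct a natural map $L\Sigma X_{h\T}\to L\TC(X)$ for every connective cyclotomic spectrum $X$. We then show that it is an equivalence when $X$ is $\THH$ of a connective $T(n-1)$-acyclic ring spectrum, and deduce Theorem~\ref{thmA} by localization. Theorem~\ref{thmB} is proved in the last subsection.

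\subsection{Lifting the norm}\label{sec:beta}

Put
\[
R=\tau_{\geq0}L\bbS\qquad\text{and}\qquad B=\tau_{\geq0}(R^{tC_p}),
\]
where $\T$ acts trivially on $R$. Thus $B$ is an $\E_\infty$-ring with $\T$-action. Since $R$ is connective, the Frobenius of $R^\triv$ factors through an equivariant map $R\to B$. Let $a\colon Y\to R$ be its fibre. The spectrum $Y$ is bounded below and $p$-local.

\begin{lemma}\label{lem:B}
The spectrum $B$ is $T(n)$-acyclic. The unit $u\colon\bbS\to R$ and the map $a\colon Y\to R$ are $T(n)$-equivalences.
\end{lemma}

\begin{proof}
Let $M=\tau_{<0}L\bbS$. Then $M^{hC_p}$ is $T(n)$-acyclic because it is bounded above, and $M_{hC_p}$ is $T(n)$-acyclic because it is a colimit of $T(n)$-acyclic spectra. So $M^{tC_p}$ is $T(n)$-acyclic. The same holds for $(L\bbS)^{tC_p}$ by Lemma~\ref{lem:chromatic}(v), hence for $R^{tC_p}$ and for $B$. This proves the claims about $B$ and $a$. Finally, $\bbS\to L\bbS$ and $R\to L\bbS$ are $T(n)$-equivalences, hence so is $u$.
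\end{proof}

We make $Y$ a cyclotomic spectrum by declaring its Frobenius to be zero. The composite $Y\to R\to B\to R^{tC_p}$ has a canonical nullhomotopy, and this promotes $a$ to a map of cyclotomic spectra $Y\to R^\triv$. No data are needed at primes $\ell\neq p$, as the $C_\ell$-Tate construction vanishes on $p$-local spectra. Let $\widetilde B$ be the cofibre of this map. Its underlying spectrum with $\T$-action is $B$.

\begin{prop}\label{prop:beta}
For connective cyclotomic spectra $X$ there is a natural map
\[
\beta_X\colon L\Sigma X_{h\T}\lto L\TC(X)
\]
with a natural homotopy $\pi_X\beta_X\simeq\nu_X$. Its cofibre is $L\TC(X\otimes\widetilde B)$.
\end{prop}

\begin{proof}
The Frobenius of $X\otimes Y$ factors through $\id\otimes\varphi_Y\colon X\otimes Y\to X\otimes Y^{tC_p}$, so it is null, naturally in $X$. Hence $\TC(X\otimes Y)$ is the fibre $((X\otimes Y)_{hC_p})^{h\T}$ of $\can$. As $X\otimes Y$ is bounded below, $\mu_{X\otimes Y}$ induces a natural equivalence
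\[
e\colon L\Sigma(X\otimes Y)_{h\T}\xrightarrow{\ \simeq\ }L\TC(X\otimes Y)
\qquad\text{with}\qquad \pi_{X\otimes Y}\, e\simeq\nu_{X\otimes Y}.
\]
We define $\beta_X$ by the diagram
\[
\begin{tikzcd}
L\Sigma X_{h\T}\ar[r,"u","\simeq"']\ar[d,dashed,"\beta_X"'] & L\Sigma(X\otimes R)_{h\T} & L\Sigma(X\otimes Y)_{h\T}\ar[l,"a"',"\simeq"]\ar[d,"e","\simeq"']\\
L\TC(X)\ar[r,"u","\simeq"'] & L\TC(X\otimes R^\triv) & L\TC(X\otimes Y).\ar[l,"a"']
\end{tikzcd}
\]
The upper maps are equivalences by Lemma~\ref{lem:B}, and the lower left map is one by Lemma~\ref{lem:CMM}. So the cofibre of $\beta_X$ is that of the lower right map, namely $L\TC(X\otimes\widetilde B)$.

The functor $(L(X\otimes-))^{h\T}$ inverts both $u$ and $a$. Naturality of $\pi$ and $\nu$ therefore gives
\[
\pi_X\beta_X\simeq u^{-1}a\,\pi_{X\otimes Y}\,e\,a^{-1}u\simeq u^{-1}a\,\nu_{X\otimes Y}\,a^{-1}u\simeq\nu_X.\qedhere
\]
\end{proof}

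\subsection{The connective case}

A ring spectrum $A$ is \emph{smooth} if it is compact as an $A\otimes A^\op$-module. The following vanishing result is the main step of the proof.

\begin{prop}\label{prop:smooth}
Let $A$ be a smooth $T(n-1)$-acyclic ring spectrum. Then $(\THH(A)\otimes B)^{h\T}$ and $(\THH(A)\otimes B)^{t\T}$ are $T(n)$-acyclic.
\end{prop}

\begin{proof}
Let $Z$ be the centre of $A$ in the sense of \cite[\S5.3.1]{HA}. It is an algebra object in the symmetric monoidal $\infty$-category of ring spectra, $A$ is a module over it in that $\infty$-category, and its underlying spectrum is $\map_{A\otimes A^\op}(A,A)$. Because $A$ is smooth, this spectrum lies in the thick subcategory generated by $\map_{A\otimes A^\op}(A\otimes A^\op,A)\simeq A$. So $Z$ is $T(n-1)$-acyclic. Together with Lemma~\ref{lem:B}, this shows that the ring spectrum $Z\otimes B$ is $T(n-1)\oplus T(n)$-acyclic. Theorem~\ref{purity} gives
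\begin{equation}\label{eq:vanishing}
T(n)\otimes K(Z\otimes B)=0.
\end{equation}

Since $\THH$ is symmetric monoidal, $\THH(Z)\otimes B$ is an algebra in spectra with $\T$-action, and $\THH(A)\otimes B$ is a module over it. The transformation $(-)^{h\T}\to(-)^{t\T}$ is lax symmetric monoidal \cite[Corollary~I.4.3]{NS}. Hence both spectra in the statement are modules over the ring spectrum
\[
P=(\THH(Z)\otimes B)^{h\T},
\]
and it suffices to show that $P$ is $T(n)$-acyclic.

Now $\THH(B)$ is the free $\E_\infty$-ring with $\T$-action on the underlying $\E_\infty$-ring of $B$ \cite[Proposition~IV.2.2]{NS}. So the identity of $B$ extends to an $\E_\infty$-map $\THH(B)\to B$ which is equivariant for the given action on $B$. The composite
\[
K(Z\otimes B)\lto(\THH(Z)\otimes\THH(B))^{h\T}\lto P
\]
of the trace and the induced map sends the class of the free module of rank one to $1\in\pi_0P$. Choose $T(n)$ to be a ring spectrum. Then the unit of $T(n)\otimes P$ factors through \eqref{eq:vanishing}, and so $T(n)\otimes P=0$.
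\end{proof}

Smoothness was needed to control the centre. We remove it by a colimit argument, which is available for $\TC$ thanks to Lemma~\ref{lem:CMM}. That finitely presented algebras are smooth is well known, compare \cite{TV}.

\begin{lemma}\label{lem:approx}
Every connective $T(n-1)$-acyclic ring spectrum is a filtered colimit of smooth connective $T(n-1)$-acyclic ring spectra.
\end{lemma}

\begin{proof}
Connective ring spectra are generated under colimits by the free algebra on a class of degree $0$. So we can write the given ring spectrum as a filtered colimit $A=\colim_j A_j$ of connective ring spectra which are compact among all ring spectra. Choose $T(n-1)$ to be a ring spectrum. The unit of $\colim_j\pi_0(T(n-1)\otimes A_j)$ is zero, so the unit is zero at some stage $j_0$. After restricting to the indices under $j_0$, every $A_j$ is $T(n-1)$-acyclic.

It remains to see that a compact ring spectrum $D$ is smooth. By \cite[Theorem~7.3.5.1]{HA}, the fibre of the multiplication $D\otimes D\to D$ corepresents the functor sending a bimodule $M$ to the space of ring sections of the trivial square-zero extension $D\oplus M\to D$. This functor preserves filtered colimits since $D$ is compact. So the fibre is a compact bimodule, and hence so is $D$.
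\end{proof}

\begin{prop}\label{prop:connective}
If $A$ is a connective $T(n-1)$-acyclic ring spectrum, then
\[
\beta_{\THH(A)}\colon L\Sigma\THH(A)_{h\T}\lto L\TC(A)
\]
is an equivalence.
\end{prop}

\begin{proof}
As functors from connective ring spectra to $T(n)$-local spectra, source and target preserve filtered colimits; for the target this is Lemma~\ref{lem:CMM}. By Lemma~\ref{lem:approx} we may thus assume that $A$ is smooth. The cofibre of the map is $L\TC(\THH(A)\otimes\widetilde B)$ by Proposition~\ref{prop:beta}. Since $\THH(A)\otimes B$ is connective, \eqref{eq:TC} exhibits it as the fibre of a map
\[
L\big((\THH(A)\otimes B)^{h\T}\big)\lto L\big((\THH(A)\otimes B)^{t\T}\big).
\]
Both terms vanish by Proposition~\ref{prop:smooth}.
\end{proof}

\subsection{The general case}

Let $\cC\in\Catperf$, and assume that $\cC$ is $T(0)$-acyclic if $n=1$. The equivalences of Lemma~\ref{lem:Stab} turn $\beta_{\THH(\Stab(\cC))}$ into a natural map
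\[
\beta_\cC\colon L\Sigma\THH(\cC)_{h\T}\lto LK(\cC).
\]
Proposition~\ref{prop:beta} and naturality of the trace with respect to $\epsilon$ give a natural homotopy $\tr\circ\beta_\cC\simeq\nu_{\THH(\cC)}$.

\begin{prop}\label{prop:acyclic}
If $\cC$ is $T(n-1)$-acyclic, then $\beta_\cC$ is an equivalence.
\end{prop}

\begin{proof}
By \eqref{eq:filtered} and Lemma~\ref{lem:CMM}, the map $\beta_{\THH(\Stab(\cC))}$ is the colimit in $T(n)$-local spectra of the maps $\beta_{\THH(\tau_{\geq0}A_S)}$. Each $A_S$ is $T(n-1)$-acyclic, hence so is its connective cover. Now apply Proposition~\ref{prop:connective}.
\end{proof}

\begin{thm}\label{thm:categories}
For every $n\geq 1$ and every $\cC\in\Catperf$ there is a natural pullback square
\[
\begin{tikzcd}
LK(\cC)\ar[r]\ar[d,"\tr"'] & LK(L_{n-1}^{p,f}\cC)\ar[d]\\
(L\THH(\cC))^{h\T}\ar[r,"\can"] & L\big((L\THH(\cC))^{t\T}\big),
\end{tikzcd}
\]
whose horizontal fibres are $L\Sigma\THH(\cC)_{h\T}$.
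\end{thm}

\begin{proof}
Put $\cC'=\Sp^\omega_{>n-1}\otimes\,\cC$. As noted after \eqref{eq:loc}, the $\infty$-category $\cC'$ is $T(n-1)$-acyclic, and $\THH(\cC')\to\THH(\cC)$ is a $T(n)$-equivalence. Proposition~\ref{prop:acyclic} thus gives natural equivalences
\[
LK(\cC')\xleftarrow{\ \beta_{\cC'}\ }L\Sigma\THH(\cC')_{h\T}\lto L\Sigma\THH(\cC)_{h\T}.
\]
The homotopy $\tr\circ\beta_{\cC'}\simeq\nu$ and the naturality of $\tr$ and $\nu$ yield a natural commutative square
\[
\begin{tikzcd}
LK(\cC')\ar[r]\ar[d,"\simeq"'] & LK(\cC)\ar[d,"\tr"]\\
L\Sigma\THH(\cC)_{h\T}\ar[r,"\nu"] & (L\THH(\cC))^{h\T}.
\end{tikzcd}
\]
We extend it to the right by the horizontal cofibres, which are given by \eqref{eq:loc} and \eqref{eq:norm}. The new square is the one in the statement. It is a pullback because it induces an equivalence on horizontal fibres.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
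Apply Theorem~\ref{thm:categories} to $\cC=\Perf(A)$. The natural map $L_{n-1}^{p,f}A\to L_{T(n-1)}A$ is a $T(n-1)$-equivalence. Its source and target are $L_{n-1}^{p,f}$-local, hence $T(n)$-acyclic. By Theorem~\ref{purity}, it induces an equivalence on $LK$.
\end{proof}

\begin{rem}\label{rem:cofibre}
Let $n\geq2$. Then $\beta_\cC$ is defined for every $\cC$, and naturality along $\cC'\to\cC$ identifies its cofibre with $LK(L_{n-1}^{p,f}\cC)$. Suppose that $\cC=\Perf(A)$ with $A$ connective. The term $S=\{A\}$ of \eqref{eq:filtered} is then a section $\Perf(A)\to\Stab(\cC)$ of $\epsilon$. By Lemma~\ref{lem:Stab} and its proof, this section induces $T(n)$-equivalences on $\THH$, $K$ and $\TC$. It therefore identifies $\beta_{\THH(A)}$ with $\beta_\cC$, and we obtain
\[
LK(L_{T(n-1)}A)\simeq L\TC(\THH(A)\otimes\widetilde B).
\]
\end{rem}

\subsection{Purity with coefficients}

\begin{proof}[Proof of Theorem~\ref{thmB}]
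(i) Let $f\colon A\to A'$ be an $E\otimes(T(n-1)\oplus T(n))$-equivalence. Replacing $E$ by $L_n^{p,f}E$ changes neither hypothesis nor conclusion, so we assume that $E$ is $L_n^{p,f}$-local. Then every bounded above spectrum $X$ with $X[\frac1p]=0$ is $E$-acyclic.

We first improve $f$. By Lemma~\ref{lem:End}, we may tensor it with $\End(V)$, where $V$ has type $n-1\geq1$. Afterwards $p$ is nilpotent in $\pi_0A$ and $\pi_0A'$. Moreover, $E\otimes\fib(f)$ is $L_n^{p,f}$-local and $T(j)$-acyclic for all $0\leq j\leq n$, so $f$ is an $E$-equivalence. Both properties persist on passing to connective covers, and by Theorem~\ref{purity} this passage does not change $LK$. So we may also assume that $A$ and $A'$ are connective.

Let $m$ be as in Lemma~\ref{lem:chromatic}(iv), and factor $f$ through the connective ring spectrum
\[
A''=A'\times_{\tau_{\leq m}A'}\tau_{\leq m}A.
\]
The map $A''\to A'$ has bounded above fibre, so it induces an equivalence on $LK$ by Theorem~\ref{purity}. It remains to treat $h\colon A\to A''$. Its fibre $I$ is the fibre of $\tau_{>m}A\to\tau_{>m}A'$. Hence $I$ is $m$-connective and $E$-acyclic, and $I[\frac1p]=0$.

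As $h$ is an isomorphism on $\pi_0$, the fibre $F_r$ of $\BGL_r(A)\to\BGL_r(A'')$ is connected, and $\Omega F_r$ is equivalent as a space to $\Omega^\infty(I^{\oplus r^2})$. This space is $E$-acyclic by Proposition~\ref{prop:loops}. So is $F_r$, being the realization of the bar construction on $\Omega F_r$. A map of spaces with $E$-acyclic fibres is an $E$-homology equivalence, since its source is the colimit of its fibres over the target. Letting $r$ tend to infinity, we find that $\BGL(A)\to\BGL(A'')$ is an $E$-homology equivalence.

For connective ring spectra, $\Omega^\infty\tau_{\geq1}K$ is the plus construction of $\BGL$ \cite[Lemma~9.39]{BGT}. So $\Sigma^\infty\Omega^\infty\tau_{\geq1}K(h)$ is an $E$-equivalence. By Lemma~\ref{lem:chromatic}(iii), the map $LK(h)$ is a retract of $L\Sigma^\infty\Omega^\infty\tau_{\geq1}K(h)$. Tensoring with $E\otimes T(n)$ proves (i).

(ii) For $1\leq j\leq n$, the spectrum $K(i)\otimes T(j)$ is zero if $i\neq j$ and is a non-zero sum of shifts of $K(j)$ if $i=j$. So $E_n\otimes T(j)$ has the Bousfield class of $K(j)$. By (i) with $E=E_n$, the functor $L_{K(n)}K$ inverts all $K(n-1)\oplus K(n)$-equivalences. This proves the first claim. It also applies to $L_{T(n-1)}A\to L_{K(n-1)}A$, which is a $K(n-1)$-equivalence of $K(n)$-acyclic ring spectra. The second claim is therefore the $K(n)$-localization of the fibre sequence in Theorem~\ref{thmA}.
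\end{proof}

Our arguments leave the following mixed form of the two theorems open.

\begin{quest}
For $n\geq3$, is $K(L_{T(n-1)}A)\to K(L_{K(n-1)}A)$ always a $T(n)$-equivalence?
\end{quest}

\section{Consequences and examples}

\subsection{Direct consequences}

Proposition~\ref{prop:acyclic} for $\cC=\Perf(A)$ is Corollary~\ref{corD}(i). Its relative form is a height $n$ analogue of Goodwillie's theorem, with no connectivity or nilpotence hypothesis.

\begin{cor}
If $A\to A'$ is a $T(n-1)$-equivalence of ring spectra, then
\[
L\fib\big(K(A)\to K(A')\big)\simeq L\Sigma\fib\big(\THH(A)\to\THH(A')\big)_{h\T}.
\]
\end{cor}

\begin{proof}
The map is an equivalence on the last term of the fibre sequence in Theorem~\ref{thmA}.
\end{proof}

The next statement is Corollary~\ref{corD}(ii).

\begin{cor}
There is an equivalence $LK(\Sp^\omega_{>n-1})\simeq L\Sigma\Sigma^\infty_+\CP^\infty$.
\end{cor}

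\begin{proof}
The map $\THH(\Sp^\omega_{>n-1})\to\THH(\bbS)=\bbS$ is a $T(n)$-equivalence, and $\T$ acts trivially on its target. Now apply Proposition~\ref{prop:acyclic}.
\end{proof}

Theorem~\ref{thmB} shows that $K(n)$-local $K$-theory cannot distinguish the telescopic tower of a ring spectrum from its chromatic tower.

\begin{cor}
For $n\geq2$, $j\geq0$ and every ring spectrum $A$, the map $K(L_j^{p,f}A)\to K(L_jA)$ is a $K(n)$-equivalence.
\end{cor}

\begin{proof}
The map $L_j^{p,f}A\to L_jA$ is a $K(i)$-equivalence for every $i\geq1$.
\end{proof}

\subsection{Examples of non-vanishing}

\begin{cor}\label{cor:criterion}
Let $A$ be a $T(n-1)$-acyclic ring spectrum. Then $K(A)$ is $K(n)$-acyclic if and only if $\THH(A)$ is.
\end{cor}

\begin{proof}
Put $X=K(n)\otimes\THH(A)$. By Proposition~\ref{prop:acyclic}, we have to show that $X_{h\T}=0$ implies $X=0$. The cofibre sequence $\T_+\to S^0\to S^{\mathbb C}$ and the Thom isomorphism give a cofibre sequence
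\[
MU\otimes X\lto MU\otimes X_{h\T}\lto\Sigma^2MU\otimes X_{h\T}.
\]
So $MU\otimes X=0$. As $X$ is a sum of shifts of $K(n)$ and $MU\otimes K(n)\neq0$, this forces $X=0$.
\end{proof}

For Corollary~\ref{corD}(iii), we give $K(n)$ any structure of an $\E_1$-algebra over the completed Johnson--Wilson spectrum $\widehat{E(n)}$, as in \cite{Angeltveit}, and put $k(n)=\tau_{\geq0}K(n)$.

\begin{cor}
For every $n\geq1$ we have $L_{K(n)}K(k(n))\simeq L_{K(n)}K(K(n))\neq0$.
\end{cor}

\begin{proof}
The equivalence follows from Theorem~\ref{purity}. Write $\widehat E=\widehat{E(n)}$. The ring $\pi_*(K(n)\otimes_{\widehat E}K(n)^\op)$ is an exterior algebra over $K(n)_*$ on $n$ classes of odd degree. Hence the K\"unneth spectral sequence for $\THH(K(n)/\widehat E)$ starts from a divided power algebra on classes of even total degree and collapses; see \cite[\S5]{Angeltveit} for both facts. In particular, $\THH(K(n)/\widehat E)\neq0$. This spectrum is a base change of $\THH(K(n))$, so $\THH(K(n))\neq0$.

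By the cyclic bar construction, $\THH(K(n))$ lies in the localizing subcategory generated by $K(n)$. It is therefore $L_n$-local and $K(i)$-acyclic for $i<n$. Being non-zero, it is not $K(n)$-acyclic, and we conclude by Corollary~\ref{cor:criterion}.
\end{proof}

We can now list all Bousfield classes for which $K(n)$-local purity holds.

\begin{cor}\label{cor:optimal}
Let $n\geq2$ and let $M$ be a spectrum. The functor $L_{K(n)}K$ inverts all $M$-equivalences of ring spectra if and only if $M\otimes K(n-1)$ and $M\otimes K(n)$ are both non-zero.
\end{cor}

\begin{proof}
If $M\otimes K(j)\neq0$, then a shift of $K(j)$ is a retract of $M\otimes K(j)$, so every $M$-equivalence is a $K(j)$-equivalence. Theorem~\ref{thmB} thus shows that the condition is sufficient.

Conversely, suppose that $M\otimes K(j)=0$ for some $j\in\{n-1,n\}$. Choose $V$ of type $j$. The ring spectrum $A=\End(V)\otimes E_j$ has the Bousfield class of $K(j)$, so $A\to0$ is an $M$-equivalence. We claim that $L_{K(n)}K(A)\neq0$. If $j=n-1$, then $L_{K(n)}K(A)\simeq L_{K(n)}K(E_{n-1})$ by Lemma~\ref{lem:End}. The ring spectrum $K(E_{n-1})$ is not $T(n)$-acyclic \cite[Theorem~A]{Yuan}, hence not $K(n)$-acyclic. If $j=n$, then Lemma~\ref{lem:End} gives $L_{K(n)}\THH(A)\simeq L_{K(n)}\THH(E_n)$. This spectrum has $E_n$ as a retract, so Corollary~\ref{cor:criterion} applies.
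\end{proof}

\subsection{The \textit{K}-theory of local spheres}\label{sec:spheres}

Let $\T$ act trivially on $L\bbS$. By Lemma~\ref{lem:chromatic}(v), the $C_p$-norm induces an equivalence $L((L\bbS)_{hC_p})\to(L\bbS)^{hC_p}$. We obtain a $\T/C_p$-equivariant map
\begin{equation}\label{eq:theta}
L\bbS\xrightarrow{\ \psi\ }(L\bbS)^{hC_p}\xleftarrow{\ \simeq\ }L\big((L\bbS)_{hC_p}\big).
\end{equation}
Taking homotopy orbits, localizing, and using $\T/C_p\cong\T$ gives the transfer
\[
\theta\colon L\Sigma^\infty_+\CP^\infty\lto L\Sigma^\infty_+\CP^\infty.
\]

\begin{proof}[Proof of Theorem~\ref{thmC}]
We use the notation of Sections~\ref{sec:cyclotomic} and~\ref{sec:beta}. By Remark~\ref{rem:cofibre}, the spectrum $LK(L_{T(n-1)}\bbS)$ is the $T(n)$-localized cofibre of
\[
\alpha=\TC(a)\colon(Y_{hC_p})^{h\T}\simeq\TC(Y)\lto\TC(R^\triv).
\]
We analyse the target through its Frobenius lift, as in \cite[\S IV.3]{NS}. Let $\Psi$ be the endomorphism $\psi^{h\T}$ of $R^{h\T}\simeq(R^{hC_p})^{h\T}$. Then $\TC(R^\triv)$ is the fibre of $\can\circ(\id-\Psi)$, so there is a fibre sequence
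\[
\fib(\id-\Psi)\lto\TC(R^\triv)\xrightarrow{\ \rho\ }\fib(\can)=(R_{hC_p})^{h\T}.
\]
The octahedral axiom gives a fibre sequence
\begin{equation}\label{eq:octahedral}
\fib(\id-\Psi)\lto\cofib(\alpha)\lto\cofib(\rho\alpha),
\end{equation}
whose outer terms we now identify.

We have $R^{h\T}\simeq R\oplus\map(\Sigma^\infty\CP^\infty,R)$, and $\Psi$ is restriction along the $p$-th power map of $\CP^\infty$. Choose this map to be pointed and cellular. Then $\id-\Psi$ is zero on the first summand. On the second summand it respects the skeletal filtration, which is complete, and it acts on the graded piece $\Sigma^{-2k}R$ by $1-p^k$ for each $k\geq1$. Since $R$ is $p$-local, it is an equivalence there. Thus $\fib(\id-\Psi)\simeq R\oplus\Sigma^{-1}R$.

To compute $\rho\alpha$, we use a formal observation. Let $f,g\colon U\to V$ and $c\colon V\to W$ be maps of spectra, so that
\[
\fib(c(f-g))\simeq\Eq(cf,cg)\simeq U\times_{V\times V}(V\times_WV).
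\]
The canonical map from this spectrum to $\fib(c)$ is induced by the difference map $V\times_WV\to\fib(c)$. Suppose given a map $x$ into $U$, together with lifts $f'$ and $g'$ of $fx$ and $gx$ to $\fib(c)$. Concatenating the two nullhomotopies, $cfx\simeq0\simeq cgx$, lifts $x$ to $\Eq(cf,cg)$. The component of this lift in $V\times_WV$ factors through $\fib(c)\times\fib(c)$, so its image in $\fib(c)$ is $f'-g'$.

The nullhomotopy of $Y\to R\to R^{tC_p}$ that makes $a$ cyclotomic amounts to an equivariant map $b\colon Y\to R_{hC_p}$ together with a homotopy $\Nm_{C_p}\circ b\simeq\psi\circ a$. By construction, $\alpha$ is the concatenated lift just described, for the data
\[
f=\id,\quad g=\Psi,\quad c=\can,\quad x=a^{h\T}\iota_Y,\quad f'=(a_{hC_p})^{h\T},\quad g'=b^{h\T}\iota_Y.
\]
Hence $\rho\alpha\simeq(a_{hC_p})^{h\T}-b^{h\T}\iota_Y$. Recall that $\iota_Y\mu_Y$ is the $\T$-norm of $Y$, and that $\mu_R$ is the $\T$-norm of $R_{hC_p}$. Naturality of the $\T$-norm gives
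\[
\rho\alpha\circ\mu_Y\simeq\mu_R\circ\Sigma(a_{h\T}-b_{h\T}),
\]
where $b_{h\T}$ takes values in $(R_{hC_p})_{h\T}\simeq R_{h\T}$. The maps $\mu_Y$ and $\mu_R$ are $p$-adic equivalences. By Lemma~\ref{lem:B}, the map $a$ gives an equivariant identification $LY\simeq LR\simeq L\bbS$. Under it, the homotopy $\Nm_{C_p}\circ b\simeq\psi\circ a$ identifies $Lb$ with \eqref{eq:theta}. So $L(\rho\alpha)$ is equivalent to $\Sigma(\id-\theta)$, and the $T(n)$-localization of \eqref{eq:octahedral} is the asserted fibre sequence.

The last claim follows from Theorem~\ref{thmB}, applied to $L_{T(n-1)}\bbS\to L_{K(n-1)}\bbS$.
\end{proof}

\begin{thebibliography}{AMMN22}

\bibitem[AHR10]{AHR}
M.~Ando, M.~J. Hopkins, and C.~Rezk, \emph{Multiplicative orientations of $KO$-theory and of the spectrum of topological modular forms}, preprint, 2010.

\bibitem[AKB26]{AKB}
G.~Angelini-Knoll and H.~\"O. Bay{\i}nd{\i}r, \emph{On the integral algebraic $K$-theory of Morava $K$-theory}, arXiv:2607.21567.

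\bibitem[AMMN22]{AMMN}
B.~Antieau, A.~Mathew, M.~Morrow, and T.~Nikolaus, \emph{On the Beilinson fiber square}, Duke Math. J. \textbf{171} (2022), 3707--3806.

\bibitem[Ang08]{Angeltveit}
V.~Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. \textbf{12} (2008), 987--1032.

\bibitem[BCM20]{BCM}
B.~Bhatt, D.~Clausen, and A.~Mathew, \emph{Remarks on $K(1)$-local $K$-theory}, Selecta Math. \textbf{26} (2020).

\bibitem[BGT13]{BGT}
A.~J. Blumberg, D.~Gepner, and G.~Tabuada, \emph{A universal characterization of higher algebraic $K$-theory}, Geom. Topol. \textbf{17} (2013), 733--838.

\bibitem[BHLS23]{BHLS}
R.~Burklund, J.~Hahn, I.~Levy, and T.~M. Schlank, \emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.

\bibitem[BM26]{BenMoshe}
S.~Ben-Moshe, \emph{Algebraic $K$-theory of quotient ring spectra}, arXiv:2609.01843.

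\bibitem[Bou01]{Bousfield}
A.~K. Bousfield, \emph{On the telescopic homotopy theory of spaces}, Trans. Amer. Math. Soc. \textbf{353} (2001), 2391--2426.

\bibitem[CMM21]{CMM}
D.~Clausen, A.~Mathew, and M.~Morrow, \emph{$K$-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. \textbf{34} (2021), 411--473.

\bibitem[CMNN24]{CMNN}
D.~Clausen, A.~Mathew, N.~Naumann, and J.~Noel, \emph{Descent and vanishing in chromatic algebraic $K$-theory via group actions on ring spectra}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{57} (2024); arXiv:2011.08233.

\bibitem[DGM13]{DGM}
B.~I. Dundas, T.~G. Goodwillie, and R.~McCarthy, \emph{The local structure of algebraic $K$-theory}, Springer, 2013.

\bibitem[DR25]{DR}
S.~K. Devalapurkar and A.~Raksit, \emph{$\mathrm{THH}(\mathbb Z)$ and the image of $J$}, arXiv:2505.02218.

\bibitem[Goo86]{Goodwillie}
T.~G. Goodwillie, \emph{Relative algebraic $K$-theory and cyclic homology}, Ann. of Math. \textbf{124} (1986), 347--402.

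\bibitem[Jin26]{Jin}
Y.~Jin, \emph{Chromatic purity of dualizable categories}, arXiv:2609.26497.

\bibitem[Kuh04]{KuhnTate}
N.~J. Kuhn, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent. Math. \textbf{157} (2004), 345--370.

\bibitem[Kuh08]{KuhnGuide}
N.~J. Kuhn, \emph{A guide to telescopic functors}, Homology Homotopy Appl. \textbf{10} (2008), 291--319.

\bibitem[Lev22]{Levy}
I.~Levy, \emph{The algebraic $K$-theory of the $K(1)$-local sphere via $\mathrm{TC}$}, arXiv:2209.05314.

\bibitem[LMMT24]{LMMT}
M.~Land, A.~Mathew, L.~Meier, and G.~Tamme, \emph{Purity in chromatically localized algebraic $K$-theory}, J. Amer. Math. Soc. \textbf{37} (2024); arXiv:2001.10425.

\bibitem[Lur17]{HA}
J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[NS18]{NS}
T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. \textbf{221} (2018), 203--409.

\bibitem[Rav92]{Ravenel}
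D.~C. Ravenel, \emph{Nilpotence and periodicity in stable homotopy theory}, Ann. of Math. Stud. 128, Princeton Univ. Press, 1992.

\bibitem[TV07]{TV}
B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{40} (2007), 387--444.

\bibitem[Yua26]{Yuan}
A.~Yuan, \emph{Examples of chromatic redshift in algebraic $K$-theory}, J. Eur. Math. Soc. \textbf{28} (2026), 3453--3473.

\end{thebibliography}

\end{document}
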